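# Positivity of holonomic sequences is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Positivity Problem asks whether a sequence defined by a linear recurrence with polynomial coefficients, with all data rational, is nonnegative. We prove that it is undecidable. It is $\Pi^0_1$-complete already for one fixed monic recurrence over $\mathbb Z$, with the initial values as the only input. Ultimate Positivity is $\Sigma^0_2$-complete in the same sense. We also show that the continuous Skolem problem is undecidable for a fixed linear differential system with polynomial coefficients. The proofs use two clocks: a linear flow on a torus, observed at the two times $s$ and $s^J$, enumerates all integer tuples.

## 1. Introduction

A rational sequence is *holonomic* (P-recursive, P-finite) if it satisfies a recurrence

$$p_r(n)u_{n+r}=p_{r-1}(n)u_{n+r-1}+\dots+p_0(n)u_n,\qquad p_i\in\mathbb Q[n],\quad p_r\ne0 .$$

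Suppose we are given such a recurrence, with $p_0p_r$ free of zeros in $\mathbb N$, and rational initial values. The **Positivity Problem** asks whether $u_n\ge0$ for all $n$. The **Ultimate Positivity Problem** asks whether $u_n\ge 0$ for all large $n$. Identities between holonomic sequences are decidable by the classical closure properties [18]. Positivity is the corresponding question for inequalities, and its decidability has been open.

### Previous results

For constant coefficients, Ouaknine and Worrell [15] proved both problems decidable up to order 5. For simple characteristic roots, they decided Positivity up to order 9 and Ultimate Positivity at every order. They also showed that a decision procedure at order 6 would entail breakthroughs in Diophantine approximation.

For polynomial coefficients, the known results are partial algorithms and reductions:

- Gerhold and Kauers [5] gave a general proving method, which need not terminate. Kauers and Pillwein [10] proved termination in cases of order 2 and 3.
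- Order 2 is treated by Kenison et al., by Neumann, Ouaknine and Worrell, and by Hagihara and Kawamura [11]. There Positivity reduces to deciding minimality of solutions, and there is an algorithm that halts on almost all inputs.
- Ibrahim and Salvy [7] decide Positivity at any order for recurrences of Poincaré type with a unique simple dominant eigenvalue, for initial values outside a hyperplane.
- Further criteria were given in 2026 by Li and by Hagihara [6].

To my knowledge, neither problem was known to be undecidable. The nearest undecidability results concern other objects. One is for linear recurrence sequences over polynomial rings [4]. Another is Richardson's theorem [16], sharpened by Laczkovich [13], for functions built from $x$, $\sin x^n$ and $\sin(x\sin x^n)$. These nested sines are not holonomic.

### New results

We use monic integer recurrences

$$u_{n+r}=p_{r-1}(n)u_{n+r-1}+\dots+p_0(n)u_n\quad(n\ge0),\qquad p_i\in\mathbb Z[n],\quad 0\notin p_0(\mathbb N).\tag{1}$$

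Let $\mathcal H\subseteq\mathbb N$ be the halting set. Completeness refers to many-one reductions.

**Theorem 1.** *There are a fixed recurrence (1) and a computable map from $a\in\mathbb N$ to initial values in $\mathbb Z^r$ such that:*

- *if $a\notin\mathcal H$, then $u_n>0$ for all $n$;*
- *if $a\in\mathcal H$, then $u_n<0$ for infinitely many $n$.*

*Hence Positivity and Ultimate Positivity are undecidable, and Positivity is $\Pi^0_1$-complete.*

**Theorem 2.** *There is a fixed recurrence (1) for which Ultimate Positivity, with integer initial values as input, is $\Sigma^0_2$-complete.*

The upper bounds $\Pi^0_1$ and $\Sigma^0_2$ are immediate from the definitions. Both theorems also hold with "$>0$" in place of "$\ge0$" in the problems. By Theorem 1, termination on a given integer input is undecidable for the fixed branch-free loop

$$\textbf{while } x_0\ge0\textbf{ do }\ (n,x_0,\dots,x_{r-1}):=\Bigl(n+1,\ x_1,\dots,x_{r-1},\ \textstyle\sum_i p_i(n)x_i\Bigr).$$

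The continuous Skolem problem asks whether a solution of a linear differential equation has a zero. It has been studied for constant coefficients [2, 3]. For polynomial coefficients we prove the following.

**Theorem 3.** *There is a fixed matrix $A(t)$ over $\mathbb Q[t]$ for which the following is undecidable: given a rational vector $x(0)$, does the first coordinate of the solution of $\dot x=A(t)x$ vanish somewhere on $[0,\infty)$? Nonnegativity of that coordinate is also undecidable.*

The orders obtained are very large. The results do not settle the constant-coefficient problems, or the Skolem problem for holonomic sequences.

### Method

The construction resembles the time stretching of Kolčák, Dubut, Hasuo, Katsumata, Sprunger and Yamada [12]. If $\psi$ solves $\dot y=f(y)$, then $\psi\circ\kappa$ solves $\dot y=\dot\kappa(t)f(y)$. They use this to turn a relation between two dynamics at different times into a property of one system at a single time.

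We consider two copies of a linear torus flow, at times $s$ and $s^J$. When both copies nearly return to the origin, their winding numbers can be read off. The first copy supplies a unit of a number field, and the second supplies an algebraic integer multiplied by the $J$-th power of that unit. Dividing produces an arbitrary integer tuple (§2). This turns Hilbert's tenth problem into a sign question without nested sines (§3). A further stretch, $s=n^{1/L}$, makes the construction accessible to rational holonomic sequences (§4).

The general plan of searching for Diophantine solutions with one real variable is Richardson's [16]. The near-integrality in §2 is the classical property of Pisot numbers.

**Conventions.** Vectors carry the maximum norm. Constants, including those in $O(\cdot)$, depend only on fixed data. They never depend on the variables $a,x,B,s,n,t$.

## 2. Two clocks enumerate all integer tuples

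Fix $k\ge1$ and an even integer $d\ge k+2$. Put
$$K=\mathbb Q(2^{1/d})\subset\mathbb R,\qquad \mathcal O=\mathbb Z[2^{1/d}].$$
Order the power basis of $\mathcal O$ as $\beta_1,\dots,\beta_d$ so that $\beta_{d-1}=1$ and $\beta_d=\sqrt2$. For $\gamma\in K$, let $[\gamma]\in\mathbb Q^d$ be its coordinate vector, and let $M_\gamma$ be the rational matrix of multiplication by $\gamma$. The letter $\sigma$ denotes embeddings into $\mathbb C$.

Let $\omega=(\omega_1,\dots,\omega_d)\in K^d$ be the dual basis for the trace form. Then $[\gamma]_i=\operatorname{Tr}(\omega_i\gamma)$, so

$$[\gamma]=\gamma\,\omega+O\Bigl(\max_{\sigma\neq\mathrm{id}}|\sigma\gamma|\Bigr).\tag{2}$$

By Dirichlet's unit theorem, the logarithmic image of $\mathcal O^\times$ is a full lattice in the trace-zero hyperplane. It therefore meets the open cone in which every coordinate except that of the identity embedding is negative. Squaring a unit in this cone gives $\varepsilon\in\mathcal O^\times$ such that, for some integer $h\ge1$,

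$$\varepsilon>1,\qquad N_{K/\mathbb Q}(\varepsilon)=1,\qquad|\sigma\varepsilon|\le\varepsilon^{-1/h}\quad(\sigma\ne\mathrm{id}).$$

Put $J=5h+1$ and

$$b(s)=(s\,\omega,\ s^J\omega)\in\mathbb R^{2d}.$$

For $u,v\in\mathbb R^d$, let $X(u,v)$ consist of the first $k$ entries of

$$\Bigl(\operatorname{adj}\sum_{i=1}^d u_iM_{\beta_i}\Bigr)^{J}v,$$

where $\operatorname{adj}$ is the adjugate matrix. Thus $X:\mathbb R^{2d}\to\mathbb R^k$ is a polynomial map with integer coefficients.

**Lemma 4.** *For every sufficiently large $B$ and every $x\in\mathbb Z^k$ with $|x|\le B$, there are $s\in[B,7\varepsilon B]$ and $w\in\mathbb Z^{2d}$ such that*
$$X(w)=x,\qquad b(s)=2\pi w+O(s^{-1/h}).$$

*Proof.* Let $T$ be the power of $\varepsilon$ with $B\le T<\varepsilon B$. Then $|\sigma T|\le T^{-1/h}$ for $\sigma\neq\mathrm{id}$. Put $\rho=(2\pi)^{J-1}$.

We first construct $\xi\in\mathcal O$ that is close to $\rho$ and has $x$ as its first $k$ coordinates. Let $\lambda=\sqrt2-1$, and choose $j\in\mathbb N$ with $\lambda T^{-2}<\lambda^j\le T^{-2}$. Set

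$$\xi_0=\sum_{i=1}^kx_i\beta_i,\qquad q=\Bigl\lfloor\frac{\rho-\xi_0}{\lambda^j}\Bigr\rfloor,\qquad \xi=\xi_0+q\lambda^j .$$

Since $q\lambda^j\in\mathbb Z\beta_{d-1}+\mathbb Z\beta_d$, the first $k$ entries of $[\xi]$ are $x$. Also $|\xi-\rho|\le T^{-2}$, so $\xi>0$. For every $\sigma$ we have $\sigma\xi_0=O(T)$ and $\sigma\lambda\in\{\lambda,-1/\lambda\}$. As $q=O(T^3)$, it follows that $\sigma\xi=O(T^5)$.

Put $V=\xi T^J\in\mathcal O$. For $\sigma\ne\mathrm{id}$,
$$\sigma V=O(T^{5-J/h})=O(T^{-1/h}).$$
Define $s>0$ by $s^J=2\pi V$. Then
$$s=2\pi T(\xi/\rho)^{1/J}=2\pi T+O(T^{-1}),$$
so $s\in[B,7\varepsilon B]$ for large $B$. Take $w=([T],[V])$. By (2),
$$2\pi[T]=s\,\omega+O(T^{-1/h}),\qquad 2\pi[V]=s^J\omega+O(T^{-1/h}).$$
Finally, $\det M_T=1$, so $(\operatorname{adj}M_T)^J[V]=[T^{-J}V]=[\xi]$. Hence $X(w)=x$. ∎

## 3. A test function

Fix integer polynomials $P(a,x)$ and $R(x)$, where $x=(x_1,\dots,x_k)$. The polynomial $R$ is needed only for Theorem 2; elsewhere take $R=0$.

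Let $g\ge1$ bound the total degrees of $P(a,X(w))$ and $R(X(w))$, and put $\mu=Jg+1$. Let $S\in\mathbb Q[y]$ be the Taylor polynomial of $\arcsin y$ at $0$ of order $2h\mu$. Then
$$S(\sin\delta)=\delta+O(|\delta|^{2h\mu})\qquad(|\delta|\le\pi).$$

For $s\ge1$ and $a\in\mathbb N$, define

$$D(s)=\sum_{j=1}^{2d}\bigl(1-\cos b_j(s)\bigr),\qquad W_j(s)=\frac{b_j(s)-S(\sin b_j(s))}{2\pi},\qquad Y(s)=X(W(s)),$$

$$G_a(s)=2sD(s)^h+2P(a,Y(s))^2-1,\qquad \widetilde R(s)=R(Y(s)).$$

Note that $G_a\ge-1$. Both $G_a$ and $\widetilde R$ are fixed polynomials over $\mathbb Q$ in $a$, $s$ and the bounded quantities

$$1/\pi,\qquad\omega_i,\qquad\cos b_j(s),\qquad\sin b_j(s).\tag{3}$$

**Lemma 5.** *Fix an integer $L>J$. There is a constant $C$ with the following properties.*

*(i) If $s\ge C(1+a)^g$ and $G_a(s)\le\frac12$, then there is $x\in\mathbb Z^k$ with $P(a,x)=0$ and $|\widetilde R(s)-R(x)|\le1$.*

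*(ii) Suppose $x\in\mathbb Z^k$, $P(a,x)=0$ and $B\ge\max\{|x|,\,C(1+a)^g\}$. Then there is $n\in\mathbb N$ such that $s=n^{1/L}$ satisfies*
$$B\le s\le CB,\qquad G_a(s)\le-\tfrac12,\qquad|\widetilde R(s)-R(x)|\le1.$$

*Proof.* Write $b(s)=2\pi w(s)+\delta(s)$ with $w(s)\in\mathbb Z^{2d}$ and $\delta(s)\in[-\pi,\pi)^{2d}$. Put $x(s)=X(w(s))\in\mathbb Z^k$. We use the inequalities

$$2\delta^2/\pi^2\le1-\cos\delta\le\delta^2/2\qquad(|\delta|\le\pi).\tag{4}$$

Suppose that $sD(s)^h\le1$. Then $\delta(s)=O(s^{-1/(2h)})$ by (4), so $W(s)=w(s)+O(s^{-\mu})$. Since $w(s)=O(s^J)$ and $\mu=Jg+1$, the mean value theorem gives

$$P(a,Y(s))=P(a,x(s))+O\bigl((1+a)^g/s\bigr),\qquad \widetilde R(s)=R(x(s))+O(1/s).\tag{5}$$

Take $C$ so large that both errors are at most $1/10$ whenever $s\ge C(1+a)^g$.

(i) If $G_a(s)\le\frac12$, then $sD(s)^h\le\frac34$ and $|P(a,Y(s))|\le\sqrt3/2<9/10$. By (5), the integer $P(a,x(s))$ has absolute value less than 1, so it is zero. Take $x=x(s)$.

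(ii) Let $s_*$ and $w$ be given by Lemma 4. Put $n=\lceil s_*^L\rceil$ and $s=n^{1/L}$. Then $0\le s-s_*\le s_*^{1-L}$, so
$$b(s)-b(s_*)=O(s^{J-L})=O(1/s).$$
Hence $b(s)=2\pi w+O(s^{-1/h})$, and (4) gives $sD(s)^h=O(1/s)$. After enlarging $C$, we have $B\le s\le CB$, $w(s)=w$ and $sD(s)^h\le1/10$. Thus $x(s)=x$, and (5) applies. It gives the bound on $\widetilde R$, and also $G_a(s)\le\frac2{10}+\frac2{100}-1<-\frac12$. ∎

## 4. Holonomic sequences on a stretched clock

We now approximate $G_a(n^{1/L})$ using only rational recurrences.

Identify sequences that agree for all large $n$. For a number field $F$, an $F$-valued sequence is holonomic over $F$ if its shifts span a finite-dimensional vector space over $F(n)$. We use these standard facts [18]:

- Holonomic sequences are closed under sums, termwise products and partial sums.
- A power series is D-finite exactly when its coefficient sequence is holonomic.
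- Products of D-finite series are D-finite.

If $u$ is holonomic over $F$, then its coordinates in a $\mathbb Q$-basis of $F$ are holonomic over $\mathbb Q$. Indeed, $F(n)$ is finite over $\mathbb Q(n)$, and taking a coordinate is a $\mathbb Q(n)$-linear map that commutes with the shift.

Let $\mathcal Q$ be the set of sequences $p_n/q_n$, where $p$ and $q$ are holonomic over $\mathbb Q$ and $q_n\ne0$ for all large $n$. This is a $\mathbb Q$-algebra. It contains the reciprocal of each of its members that has only finitely many zeros.

The next estimate is a simple instance of analytic de-Poissonization [8]. We include the proof.

**Lemma 6.** *Fix an integer $\ell\ge4$ and $\nu\in\{0,1\}$. For $c\in\mathbb C$, put*
$$U^{\nu}_n(c)=\ell\sum_{j=0}^n\frac{(\ell j)^\nu c^{\ell j}}{(\ell j)!}\,\frac{n!}{(n-j)!}\qquad(0^0=1).$$
*If $c$ is algebraic, this sequence is holonomic over $\mathbb Q(c)$. For fixed $c\neq0$ with $|\arg c|<\pi/\ell$, and with $s=n^{1/\ell}$,*
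$$U^\nu_n(c)=(cs)^\nu e^{cs}\bigl(1+O(n^{-1/4})\bigr).$$

*Proof.* Define the entire functions
$$f(y)=y^\nu e^y,\qquad \Psi(z)=\ell\sum_{j\ge0}\frac{(\ell j)^\nu c^{\ell j}}{(\ell j)!}z^j .$$
Then $\Psi(y^\ell)=\sum_{\zeta^\ell=1}f(\zeta cy)$, and $U^\nu_n(c)/n!$ is the coefficient of $z^n$ in $e^z\Psi(z)$. The coefficients of $\Psi$ satisfy a first-order recurrence over $\mathbb Q(c)$. Holonomicity follows from the closure properties.

Cauchy's formula on the circle $|z|=n$ gives

$$U_n^\nu(c)=\sum_{\zeta^\ell=1}\int_{-\pi}^{\pi}\Phi_n(\varphi)\,f(\zeta cs\,e^{i\varphi/\ell})\,d\varphi,\qquad \Phi_n(\varphi)=\frac{n!}{2\pi n^n}\exp(ne^{i\varphi}-in\varphi).$$

The same formula applied to $e^z$ shows that $\int_{-\pi}^{\pi}\Phi_n=1$. Stirling's formula and (4) give
$$|\Phi_n(\varphi)|=O\bigl(\sqrt n\,e^{-2n\varphi^2/\pi^2}\bigr).$$

Put $\Lambda=1+|c|s$. For $y=\zeta cs$,
$$\left|\frac{f(ye^{i\varphi/\ell})}{f(y)}-1\right|=\Bigl|\exp\bigl(i\nu\varphi/\ell+y(e^{i\varphi/\ell}-1)\bigr)-1\Bigr|\le\Lambda|\varphi|\,e^{\Lambda|\varphi|}.$$
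Since $\ell\ge4$, we have $\Lambda/\sqrt n=O(n^{-1/4})$. Substituting $\varphi=\theta/\sqrt n$, we get
$$\int_{-\pi}^{\pi}|\Phi_n(\varphi)|\,\Lambda|\varphi|e^{\Lambda|\varphi|}d\varphi
=O\Bigl(\frac{\Lambda}{\sqrt n}\int_{\mathbb R}|\theta|\,e^{-2\theta^2/\pi^2+\Lambda|\theta|/\sqrt n}\,d\theta\Bigr)=O(n^{-1/4}).$$
So the integral belonging to $\zeta$ equals $f(\zeta cs)(1+O(n^{-1/4}))$.

Finally, $|\arg c|<\pi/\ell$ implies $\operatorname{Re}(\zeta c)<\operatorname{Re}c$ for $\zeta\ne1$. For these $\zeta$, the ratio $f(\zeta cs)/f(cs)$ decays exponentially in $s$, and is therefore $O(n^{-1/4})$. ∎

**Lemma 7.** *Fix an integer $\ell\ge4$ and $\gamma\in K$. Each of the sequences*
$$1/\pi,\qquad\gamma,\qquad\cos(\gamma n^{1/\ell}),\qquad\sin(\gamma n^{1/\ell})$$
*differs from a member of $\mathcal Q$ by $O(n^{-1/4})$. Moreover, $\mathcal Q$ contains a sequence of the form $n^{1/\ell}(1+O(n^{-1/4}))$.*

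*Proof.* For the last claim, take $U^1_n(1)/U^0_n(1)$. For $1/\pi$, take the reciprocal of
$$4\sum_{j=0}^{n}\frac{(-1)^j}{2j+1}=\pi+O(1/n).$$
For $\gamma$, take

$$\gamma^{(n)}=\frac{\operatorname{Tr}(\gamma\varepsilon^n)}{\operatorname{Tr}(\varepsilon^n)}=\gamma+O(\varepsilon^{-n}).\tag{6}$$

Its numerator and denominator are rational and satisfy recurrences with constant rational coefficients.

For the trigonometric sequences, choose an integer $m\ge1$ so large that $c=m+i\gamma$ has $|\arg c|<\pi/\ell$. By Lemma 6,

$$U_n^0(c)/U_n^0(m)=\exp(i\gamma n^{1/\ell})+O(n^{-1/4}).\tag{7}$$

The denominator is rational, holonomic and at least 1. The numerator is holonomic over $K(i)$, so
$$U^0_n(c)=\sum_{j=1}^d(v_{j,n}+iv'_{j,n})\beta_j$$
with $v_j$ and $v_j'$ holonomic over $\mathbb Q$. For every embedding $\sigma$ of $K(i)$, the bound $n!/(n-j)!\le n^j$ gives
$$|\sigma U_n^0(c)|=|U_n^0(\sigma c)|\le\ell\exp(|\sigma c|\,n^{1/\ell}).$$
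The coordinates are fixed linear combinations of these conjugates. Hence $|v_{j,n}|$ and $|v'_{j,n}|$ are at most $\exp(O(n^{1/4}))$.

By (6), the members $\sum_jv_{j,n}\beta_j^{(n)}$ and $\sum_jv'_{j,n}\beta_j^{(n)}$ of $\mathcal Q$ differ from the real and imaginary parts of $U_n^0(c)$ by at most $\exp(O(n^{1/4}))\,\varepsilon^{-n}=O(1/n)$. Divide them by $U_n^0(m)$ and use (7). ∎

**Proposition 8.** *Let $\Gamma_a(s)$ be a polynomial over $\mathbb Q$ in $a$, $s$ and the quantities (3), of degree at most $m$ in $a$. There are an integer $L>J$ and sequences $f^{(0)},\dots,f^{(m)}\in\mathcal Q$ such that, for all $a\in\mathbb N$ and all $n$ beyond a fixed bound,*
$$\sum_{i=0}^m a^if^{(i)}_n=\Gamma_a(n^{1/L})+O\bigl((1+a)^m n^{-1/8}\bigr).$$

*Proof.* Let $E$ bound the degree of the polynomial in the variable $s$. Choose a multiple $L$ of $J$ with $L\ge\max\{4J,8E\}$.

At $s=n^{1/L}$, every phase $b_j(s)$ has the form $\omega_in^{1/\ell}$ with $\ell\in\{L,L/J\}$. In the coefficient of $a^i$, replace $s$ and the quantities (3) by their approximations from Lemma 7. The result is a member $f^{(i)}$ of $\mathcal Q$. Each monomial changes by $O(n^{E/L-1/4})=O(n^{-1/8})$. ∎

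The next lemma puts finitely many such sequences under one recurrence without changing signs.

**Lemma 9.** *Let $f^{(0)},\dots,f^{(m)}\in\mathcal Q$, not all eventually zero. There are $n_0\in\mathbb N$, positive rationals $c_n$ and a recurrence (1) such that each sequence $(c_nf^{(i)}_{n+n_0})_{n\ge0}$ is an integer solution of it.*

*Proof.* Multiply all the sequences by the product of the squares of their denominators. This factor is eventually positive, so we may assume that the sequences are holonomic.

The shifts of the vector $(f^{(0)},\dots,f^{(m)})$ span a finite-dimensional $\mathbb Q(n)$-space. Hence, for large $n$, its components satisfy a common relation
$$q_r(n)f_{n+r}=\sum_{j<r}q_j(n)f_{n+j},\qquad q_j\in\mathbb Z[n].$$
We may assume that $r\ge1$, that $q_0\ne0$, and that $q_r$ has positive leading coefficient. Shift the index by a large $n_0$. Then the relation holds and $q_0(n)\ne0$ for all $n\ge0$, and $q_r(n)>0$ for all $n\ge-r$.

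For any solution $f$, the sequence $u_n=f_n\prod_{i=1}^nq_r(i-r)$ satisfies
$$u_{n+r}=\sum_{j<r}\Bigl(q_j(n)\prod_{i=j+1}^{r-1}q_r(n+i-r)\Bigr)u_{n+j}.$$
This has the form (1). Multiplying by one positive integer makes the finitely many initial values integral, and hence all terms. ∎

## 5. Proof of Theorem 1

By the Davis–Putnam–Robinson–Matiyasevich theorem [14] and Lagrange's four-square theorem, there is an integer polynomial $P$ with
$$a\in\mathcal H\iff\exists x\in\mathbb Z^k:\ P(a,x)=0.$$
Apply Proposition 8 to $\Gamma_a=G_a$, and write $f_n(a)=\sum_ia^if_n^{(i)}$. Apply Lemma 9 to the sequences $f^{(i)}$ together with $1/(n+1)$. This fixes $n_0$, the factors $c_n$ and a recurrence (1), all independent of $a$.

For a sufficiently large fixed integer $C_1$, put $N(a)=C_1(1+a)^{C_1}$. Then every $n\ge N(a)$ satisfies
$$n\ge n_0,\qquad n^{1/L}\ge C(1+a)^g,\qquad|f_n(a)-G_a(n^{1/L})|\le\tfrac14,$$
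where $C$ is the constant of Lemma 5.

Given $a$, compute the finitely many rationals $f_n(a)$ with $n_0\le n<N(a)$. Choose a positive integer $\Omega(a)$ that exceeds $(n+1)|f_n(a)|$ for all these $n$. Set
$$z_n=f_n(a)+\frac{\Omega(a)}{n+1},\qquad u_n=c_nz_{n+n_0}.$$
The sequence $u$ is a linear combination of fixed integer solutions of (1), with coefficients $1,a,\dots,a^m,\Omega(a)$. Its initial values are therefore integers computable from $a$. The reduction uses only finitely many fixed constants, so the implied constants above need not be made explicit.

Suppose $a\notin\mathcal H$. For $n_0\le n<N(a)$, we have $z_n>0$ by the choice of $\Omega(a)$. For $n\ge N(a)$, Lemma 5(i) gives $G_a(n^{1/L})>\frac12$, so $z_n>\frac14$. Thus $u_n>0$ for all $n$.

Suppose $a\in\mathcal H$. Fix an integer zero $x$ of $P(a,\cdot)$, and let $B\to\infty$ in Lemma 5(ii). This gives infinitely many $n$ with $f_n(a)\le-\frac14$. Since $\Omega(a)/(n+1)\to0$, we have $u_n<0$ infinitely often. ∎

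## 6. Proof of Theorem 2

Let $Z_a$ be the $a$-th computably enumerable subset of $\mathbb N$. The set $\{a:Z_a\text{ is finite}\}$ is $\Sigma^0_2$-complete [17]. We use two published refinements of the solution of Hilbert's tenth problem.

- **Single-fold exponential representation** (Matiyasevich; see Jones and Matiyasevich [9]). There is an integer polynomial $P_0$ such that
$$P_0(a,y,v_1,\dots,v_p,2^{v_1},\dots,2^{v_p})=0$$
has exactly one solution $v\in\mathbb N^p$ if $y\in Z_a$, and none otherwise.
- **Short witnesses for exponentiation** (Adleman and Manders [1]). There is an integer polynomial $P_1$ such that, for $v,z\in\mathbb N$, we have $z=2^v$ if and only if $P_1(v,z,\tau)=0$ for some tuple $\tau$ of natural numbers. When $z=2^v$, the tuple $\tau$ can be chosen with binary length polynomial in that of $(v,z)$.

**Lemma 10.** *There are integer polynomials $P(a,x)$ and $R(x)$ with the following properties.*

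*(a) If $Z_a$ is finite, then $R$ is bounded on the integer zeros of $P(a,\cdot)$.*

*(b) If $Z_a$ is infinite, then there is a sequence of integer zeros $x$ along which $R(x)\to+\infty$ and $\log(2+|x|)=o(R(x))$.*

*Proof.* For unknowns $y,v_i,z_i,\tau_i$ over $\mathbb N$, put
$$P=P_0(a,y,v,z)^2+\sum_{i=1}^pP_1(v_i,z_i,\tau_i)^2,\qquad R=y+\sum_{i=1}^pz_i.$$
If $Z_a$ is finite, only finitely many triples $(y,v,z)$ occur in zeros of $P$, so $R$ is bounded on the zeros.

If $Z_a$ is infinite, let $y\to\infty$ in $Z_a$ and choose short witnesses $\tau_i$. Then $R\to\infty$. Since $y,v_i,z_i\le R$, every unknown has binary length $(\log R)^{O(1)}=o(R)$.

Finally, replace each unknown by a sum of four squares of integer unknowns. Both properties are preserved. ∎

Use these $P$ and $R$ in §3, and apply Proposition 8 to $\Gamma_a=\widetilde R^{\,2}G_a$. Let $\eta_n=\sum_{j=1}^n1/j$, which is holonomic. For each fixed $a$,
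$$z_n(a):=\sum_ia^if_n^{(i)}+\eta_n=\widetilde R(s)^2G_a(s)+\eta_n+o(1),\qquad s=n^{1/L}.$$

Suppose $Z_a$ is finite, and let $n$ be large. If $G_a(s)>\frac12$, then $\widetilde R(s)^2G_a(s)\ge0$. Otherwise Lemmas 5(i) and 10(a) bound $|\widetilde R(s)|$ independently of $n$, while $G_a(s)\ge-1$. So $\widetilde R(s)^2G_a(s)$ is bounded below, and $z_n(a)\to+\infty$.

Suppose $Z_a$ is infinite. Apply Lemma 5(ii) to the zeros $x$ of Lemma 10(b), with $B=\max\{|x|,R(x)\}$. Its hypothesis holds for all but finitely many of them, because $B\to\infty$. We obtain indices $n\to\infty$ with
$$\eta_n=O(\log B)=o(R(x)),\qquad\widetilde R(s)^2G_a(s)\le-\tfrac12(R(x)-1)^2.$$
Along these indices, $z_n(a)\to-\infty$.

Thus $z(a)$ is ultimately positive exactly when $Z_a$ is finite. Apply Lemma 9 to the $f^{(i)}$ and $\eta$. The sequence $c_nz_{n+n_0}(a)$ then solves a fixed recurrence (1), with integer initial values computable from $a$. ∎

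## 7. Proof of Theorem 3

Let $\mathcal E$ be the set of rational linear combinations of coordinates of solutions of systems $\dot x=A(t)x$, with $A$ over $\mathbb Q[t]$ and $x(0)$ rational. Direct sums and tensor products show that $\mathcal E$ is a $\mathbb Q$-algebra. It contains $t$ and $e^{-t}$, and it is closed under $f\mapsto\int_0^tf$. It is also closed under the time stretch $f(t)\mapsto f(t^j)$, which replaces $A(t)$ by $jt^{j-1}A(t^j)$.

We first approximate the quantities (3), at $s=t\to\infty$, by quotients of members of $\mathcal E$ with error $O(e^{-t})$.

For $1/\pi$, use the reciprocal of $4\bigl(\int_0^te^{-y^2}dy\bigr)^2$.

The matrices $M_\gamma$, for $\gamma\in K$, are simultaneously diagonalizable with eigenvalues $\sigma\gamma$. Hence
$$\widehat\gamma(t):=\frac{\operatorname{tr}\bigl(M_\gamma\exp(t^{J+1}M_\varepsilon)\bigr)}{\operatorname{tr}\exp(t^{J+1}M_\varepsilon)}=\gamma+O\bigl(e^{-(\varepsilon-1)t^{J+1}}\bigr).$$

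The row vector $\beta=(\beta_1,\dots,\beta_d)$ satisfies $\beta M_\gamma=\gamma\beta$ and $\beta\,[1]=1$. So, for $j\in\{1,J\}$,
$$\cos(\gamma t^j)=\beta\,\cos(t^jM_\gamma)\,[1],$$
and likewise for the sine. The entries of $\cos(t^jM_\gamma)$ and $\sin(t^jM_\gamma)$ lie in $\mathcal E$ and are bounded by $\exp(O(t^J))$. Replacing each $\beta_i$ by $\widehat\beta_i(t)$ therefore causes an error $O(e^{-t})$.

Take $P$ as in §5 and substitute these approximations into $G_a$. Every denominator used tends to $\pi$ or to $+\infty$. We obtain fixed $q,f_0,\dots,f_m\in\mathcal E$ and a bound $N(a)=C_2(1+a)^{C_2}$, with $C_2$ a fixed integer, such that for $t\ge N(a)$,
$$q(t)\ge1,\qquad t\ge C(1+a)^g,\qquad\Bigl|\frac{\sum_ia^if_i(t)}{q(t)}-G_a(t)\Bigr|\le\frac14 .$$
Here $C$ is the constant of Lemma 5 for $L=J+1$.

Grönwall's inequality gives computable bounds for the $f_i$ on $[0,N(a)]$. We can therefore compute a positive integer $\Omega(a)$ such that
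$$z_a(t)=\sum_ia^if_i(t)+\Omega(a)e^{-t}$$
is positive on $[0,N(a)]$.

If $a\notin\mathcal H$, Lemma 5(i) shows that $z_a>0$ on all of $[0,\infty)$. If $a\in\mathcal H$, Lemma 5(ii) gives arbitrarily large $t$ with $z_a(t)\le-\frac14+\Omega(a)e^{-t}<0$. Since $z_a(0)>0$, the function $z_a$ then has a zero.

Finally, take the direct sum of systems defining $f_0,\dots,f_m$ and $e^{-t}$, and scale their initial vectors by $1,a,\dots,a^m,\Omega(a)$. The function $z_a$ is a fixed nonzero rational linear form in the state of this fixed system. A rational change of basis makes it the first coordinate. ∎
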